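\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathcal F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\qq}{\mathfrak q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{\overline{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\sprod}[2]{\left\langle #1,#2 \right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Anderson Localization of the Fr\"ohlich Polaron}
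\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Fr\"ohlich polaron, without ultraviolet cutoff, in a random potential of Anderson type. We prove pure point spectrum and strong dynamical localization in three regimes: near the bottom of the spectrum in three dimensions, for every coupling and every disorder; up to any given energy, for every coupling and large disorder; and, for weak coupling, up to any energy below which the uncoupled electron is localized. In the last two regimes the energy may lie above any number of phonon thresholds, where the Hamiltonian has essential spectrum even if the electron is confined to a box. The main step is a Wegner estimate that holds at all energies. It rests on the pull-through formula and on the representation of the ultraviolet part of the interaction as a divergence.
\end{abstract}

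\section{Introduction}

An electron in a disordered polar crystal is described, in Fr\"ohlich's theory of optical phonons, by the formal expression
\begin{equation}\label{def-H}
 H_\omega=-\Delta+\lambda V_\omega(x)+N+\sqrt{\alpha}\int_{\R^d}\big[e^{ikx}a(k)+e^{-ikx}a^*(k)\big]\frac{dk}{|k|^{(d-1)/2}} .
\end{equation}
Here $N$ counts the phonons, $\alpha$ is the coupling constant and $\lambda$ is the strength of the disorder. The potential $V_\omega\geq 0$ takes independent, identically distributed values on the unit cubes of $\R^d$. The almost sure infimum of the spectrum is the ground state energy $\Sigma$ of the polaron without disorder. For $\alpha=0$ the electron is known to be localized at low energy, at large disorder, and in one dimension. The effect of phonons on localization is an old topic in physics \cite{Anderson,BronoldFehske}, but to our knowledge localization has not been proved for \eqref{def-H} with $\alpha>0$ in any regime.

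The purpose of this paper is to prove it in the counterparts of all three cases. Let $P_\omega$ be the spectral projection of $H_\omega$ for $(-\infty,E_*]$, and let $\chi_x$ restrict the electron to the unit cube at $x\in\Z^d$. We show that
\begin{equation}\label{intro-dyn}
 \EE\,\sup_{t\in\R}\norm{\chi_x e^{-itH_\omega}P_\omega\chi_y}\leq Ce^{-|x-y|^{1/7}},
\end{equation}
and that, almost surely,
\begin{equation}\label{intro-pp}
 \Ran P_\omega\subset\HH_{\rm pp}(H_\omega),
\end{equation}
in each of the following situations:
\begin{itemize}
\item[(a)] $d=3$, $\alpha>0$ and $\lambda>0$ are arbitrary, and $E_*>\Sigma$ is close enough to $\Sigma$.
\item[(b)] $d$, $\alpha$ and $E_*$ are arbitrary, and $\lambda$ is large enough.
\item[(c)] The operator $-\Delta+\lambda V_\omega$ satisfies the usual fractional moment bound up to the energy $E_*$, and $\alpha$ is small enough. For $d=1$ this covers every $\lambda>0$ and every $E_*$.
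\end{itemize}
The norm in \eqref{intro-dyn} is the operator norm, so the bound is uniform in the initial state of the phonon field. By \eqref{intro-pp}, every orbit in $\Ran P_\omega$ is precompact. Hence the phonons do not escape either.

The cases (b) and (c) include energies above $\Sigma+1$, where phonons can be emitted and absorbed, and this is where the main difficulty lies. Let $H_\Lambda$ be the Hamiltonian with the electron confined to a cube $\Lambda$ of side $L$. If $e$ belongs to its spectrum, then $e+1$ belongs to its essential spectrum, because a phonon may be added far away from $\Lambda$. The number of states in an energy interval may thus be infinite, and the trace bounds on which multiscale analysis usually relies are false. We prove that nevertheless, at all energies,
\begin{equation}\label{intro-wegner}
 \PP\big(\dist(E,\sigma(H_\Lambda))\leq\eta\big)\leq CL^{\kappa}\eta^{\gamma}
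\end{equation}
with some $\gamma>0$. The reason is the following. An eigenvector $\Psi$ with eigenvalue $e$ formally satisfies
\[
 a(k)\Psi=-\sqrt\alpha\,(H_\Lambda+1-e)^{-1}|k|^{-(d-1)/2}e^{-ikx}\Psi .
\]
If $e-1$ has distance $\delta$ from the spectrum, then $\Psi$ can therefore only contain phonons to which the electron is coupled with a strength of order $\delta$ or more. Although the form factor is not square integrable, the number of such modes is bounded by a power of $L/\delta$. The same then holds for the number of such eigenvalues. All other points of the spectrum are $\delta$-close to a shifted copy of its lower part. By induction on the energy, the spectrum is a very thin set.

The count of the modes uses the idea on which Griesemer and W\"unsch \cite{GW} base their construction of the Fr\"ohlich Hamiltonian and their description of its domain. The form factor is split at an auxiliary momentum $K$, and the part above $K$ is written as the divergence, in the position of the electron, of a vector field of small norm. This device goes back to Lieb and Yamazaki \cite{LY,LT}. It also underlies the Gross transform and is closely related to the bound of Frank and Schlein \cite{FS}. As in \cite{GW}, we treat a class of form factors in arbitrary dimension. The constant frequency of the phonons, on the other hand, is essential. We make no claim about dispersive phonons or positive temperature, and we do not prove that the stretched exponential in \eqref{intro-dyn} can be replaced by an exponential.

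For $\alpha=0$, localization in the continuum is well understood \cite{HoldenMartinelli,GerminetKlein,AENSS,HSS}. For $\alpha>0$, the closest work we know is that of Mavi and Schenker \cite{MaviSchenker} on the disordered Holstein model. For small hopping, they prove decay of the resolvent and a form of dynamical localization of the particle position. Their model lives on a lattice, and a particle in a box is coupled to finitely many oscillators. The recent results \cite{Schmidt,Mitrouskas} on the spectrum of the Fr\"ohlich Hamiltonian concern the case $\lambda=0$. We define the model and count the modes in Section~\ref{sec:model}. The estimate \eqref{intro-wegner} is proved in Section~\ref{sec:wegner}, the bound \eqref{intro-dyn} in Section~\ref{sec:msa}, and the inclusion \eqref{intro-pp} in Section~\ref{sec:pp}. The appendices contain the pull-through formula, Appendix~\ref{app:pull}, and local estimates for the resolvent, Appendix~\ref{app:local}.

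\section{The Fr\"ohlich Hamiltonian with a random potential}\label{sec:model}

This section fixes the notation and the hypotheses. We then show that an electron in a cube is coupled, up to a small error, to polynomially many modes.

Let $d\geq1$, let $\FF$ be the symmetric Fock space over $\hh:=L^2(\R^d,dk)$, and let $\HH:=L^2(\R^d;\FF)$. We write $a(f)$, $a^*(f)$ and $\phi(f)=a(f)+a^*(f)$ for the annihilation, creation and field operators, and $\one_B$ for the characteristic function of a set $B$. By a \emph{cube} we mean an open cube with vertices in $\Z^d$ and edges parallel to the axes. If $\Lambda$ is a cube or $\R^d$, we set
\[
 \HH_1(\Lambda):=H^1_0(\Lambda;\FF)\cap D(N^{1/2}),\qquad \norm{\Psi}_1^2:=\norm{\nabla\Psi}^2+\|(N+1)^{1/2}\Psi\|^2 .
\]
Extension by zero makes $\HH_1(\Lambda)$ a closed subspace of $\HH_1(\R^d)$. Only the electron is confined, and $\FF$ does not depend on $\Lambda$.

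Let $G^K_x(k):=e^{-ikx}v(k)\one_{\{|k|\leq K\}}$. We assume throughout that the form factor satisfies
\begin{align*}
 (v1)\quad & v\in L^2_{\rm loc}(\R^d)\quad\text{and}\quad v(k)=v(-k),\\
 (v2)\quad & D_K:=\int_{|k|>K}\frac{|v(k)|^2}{k^2}\,dk\leq CK^{-2\tau}\quad\text{for some $\tau>0$ and all $K\geq1$}.
\end{align*}
The form factor in \eqref{def-H} satisfies these conditions with $\tau=1/2$ in every dimension. By Theorem~2.2 and Corollary~2.3 of \cite{GW}, the limit $\sprod{\Phi}{\phi(G)\Psi}:=\lim_{K\to\infty}\sprod{\Phi}{\phi(G^K)\Psi}$ exists on $\HH_1(\R^d)$, and this form is infinitesimally bounded with respect to $-\Delta+N$. For a bounded function $W\geq0$, the form
\[
 \qq(\Phi,\Psi):=\sprod{\nabla\Phi}{\nabla\Psi}+\sprod{\Phi}{W\Psi}+\langle N^{1/2}\Phi,N^{1/2}\Psi\rangle+\sqrt\alpha\sprod{\Phi}{\phi(G)\Psi}
\]
is therefore closed and semibounded on $\HH_1(\Lambda)$. We denote the associated self-adjoint operator in $L^2(\Lambda;\FF)$ by $H_\Lambda$. In the random case, $W=\lambda V_\omega$ with $V_\omega:=\sum_{j\in\Z^d}\omega_j\chi_j$, where $\chi_j$ is the characteristic function of $j+[0,1)^d$, and $H_\omega:=H_{\R^d}$. We assume throughout:
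\begin{itemize}
\item[$(\varrho)$] The $\omega_j$ are independent and have a common density $\varrho$ of bounded variation on $\R$, whose support lies in $[0,1]$ and contains $0$.
\end{itemize}
The uniform distribution on $[0,1]$ is an example. The resolvent of $H_\Lambda$ is strongly continuous in $\omega$, which takes care of measurability below. Translating the electron and the phonons together shows that the distribution of our finite-volume quantities is invariant under $\Z^d$.

We fix numbers $\alpha_1,\lambda_1>0$ and $\Eb\in\R$, and we consider $\alpha\in[0,\alpha_1]$ and $\lambda\geq\lambda_1$. Unless stated otherwise, constants may depend on $d,v,\varrho,\alpha_1,\lambda_1,\Eb$, but not on $\alpha$, $\lambda$, $W$ or $\Lambda$. Since $W\geq0$, there is a constant $b$ such that
\begin{equation}\label{coercive}
 \qq(\Psi,\Psi)\geq\tfrac12\norm{\Psi}_1^2-b\norm{\Psi}^2 .
\end{equation}
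In particular $H_\Lambda\geq-b$. By the spectral theorem,
\begin{align}
 \norm{\Psi}_1&\leq C\norm{\Psi} &&\text{if }\Psi\in\Ran\one_{(-\infty,\Eb+1]}(H_\Lambda),\label{low-energy}\\
 \|(H_\Lambda-z)^{-1}\Psi\|_1&\leq C\delta^{-1}\norm{\Psi} &&\text{if }\Rea z\leq\Eb,\ \dist(z,\sigma(H_\Lambda))\geq\delta,\ \delta\in(0,1].\label{res-bound}
\end{align}

We will also work in $\hh\otimes\HH$, where operators in $\hh$ act on the first factor, and operators and norms in $\HH$ refer to the second. Let $a:D(N^{1/2})\to\hh\otimes\HH$ be defined by $\sprod{f\otimes\Phi}{a\Psi}=\sprod{\Phi}{a(f)\Psi}$. Then $\norm{a\Psi}=\|N^{1/2}\Psi\|$ and $\norm{a^*\Phi}\leq\norm{\Phi}_1$. For an orthogonal projection $\Pi$ in $\hh$, let $\Gamma(\Pi)$ be the projection of $\FF$ onto the Fock space over $\Ran\Pi$, and let $\Pi^\perp:=1-\Pi$. Then
\begin{equation}\label{Gamma}
 \norm{(1-\Gamma(\Pi))\Psi}^2\leq\langle\Psi,d\Gamma(\Pi^\perp)\Psi\rangle=\|\Pi^\perp a\Psi\|^2 .
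\end{equation}
Finally, $G^K:\HH\to\hh\otimes\HH$ denotes the bounded operator $(G^K\Psi)(x):=G^K_x\otimes\Psi(x)$. The next lemma is the argument of \cite[Lemma~2.1]{GW}, applied to this operator.

\begin{lemma}\label{lm:UV}
For $\Phi\in\hh\otimes\HH_1(\R^d)$ and $\Psi\in\HH_1(\R^d)$, the limit $\sprod{\Phi}{G\Psi}:=\lim_{K\to\infty}\langle\Phi,G^K\Psi\rangle$ exists, and for $K\geq1$,
\[
 \big|\sprod{\Phi}{G\Psi}-\langle\Phi,G^K\Psi\rangle\big|\leq2D_K^{1/2}\norm{\Phi}_1\norm{\Psi}_1 .
\]
In particular, $|\sprod{\Phi}{G\Psi}|\leq C\norm{\Phi}_1\norm{\Psi}_1$.
\end{lemma}

\begin{proof}
For $K'>K$, let $A_x(k):=k|k|^{-2}(G^{K'}_x-G^K_x)(k)$. Then $G^{K'}_x-G^K_x=i\nabla_x\cdot A_x$ and $\norm{A_x}^2\leq D_K$. An integration by parts in $x$ gives
\[
 \big|\langle\Phi,(G^{K'}-G^K)\Psi\rangle\big|\leq D_K^{1/2}\big(\norm{\nabla\Phi}\norm{\Psi}+\norm{\Phi}\norm{\nabla\Psi}\big),
\]
and the assertions follow from $(v2)$.
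\end{proof}

\begin{lemma}\label{lm:modes}
There is a constant $\kappa_0$ with the following property. For every cube $\Lambda$ of side at most $L$ and every $\eps\in(0,1]$, there is an orthogonal projection $\Pi$ in $\hh$ with $\rank\Pi\leq(2L/\eps)^{\kappa_0}$ such that
\[
 |\sprod{\Phi}{G\Psi}|\leq\eps\norm{\Phi}_1\norm{\Psi}_1
\]
for all $\Psi\in\HH_1(\R^d)$ and all $\Phi\in\hh\otimes\HH_1(\Lambda)$ with $\Pi\Phi=0$.
\end{lemma}

\begin{proof}
Choose $K=C\eps^{-1/\tau}\geq1$ with $2D_K^{1/2}\leq\eps/2$. By $(v1)$ and $(v2)$, we have $\|G^K_0\|\leq CK$, and hence $\|G^K_x-G^K_y\|\leq CK^2|x-y|$. There is therefore a set of at most $(CLK^2/\eps)^d$ points $y$ such that every $G^K_x$ with $x\in\Lambda$ has distance at most $\eps/2$ from one of the vectors $G^K_y$. Let $\Pi$ project onto the span of these vectors. Then $\|\Pi^\perp G^K_x\|\leq\eps/2$ for $x\in\Lambda$, so that $|\langle\Phi,G^K\Psi\rangle|\leq\frac\eps2\norm{\Phi}\norm{\Psi}$. Lemma~\ref{lm:UV} bounds the remainder. The constants in the rank can be absorbed in $\kappa_0$ because $2L/\eps\geq2$.
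\end{proof}

\section{The spectrum in a cube and the Wegner estimate}\label{sec:wegner}

In this section we prove \eqref{intro-wegner}, together with its version for two cubes, see Theorem~\ref{thm:wegner}. The first two results are deterministic. For a closed set $X\subset[-b,\infty)$, we write $X_E:=X\cap(-\infty,E]$ and
\[
 F_\delta(X):=\{e\in X_{\Eb}\ |\ \dist(e-1,X)\geq\delta\}.
\]

\begin{prop}\label{prop:count}
There is a constant $\nu\geq1$ such that for every cube $\Lambda$ of side at most $L$ and every bounded $W\geq0$, the set $X=\sigma(H_\Lambda)$ satisfies
\begin{equation}\label{sparse}
 \#F_\delta(X)\leq(2L/\delta)^\nu\qquad\text{for all }\delta\in(0,1].
\end{equation}
\end{prop}

The use of the pull-through formula to obtain compactness is familiar from the construction of ground states \cite{Froehlich,GLL}. Here it is applied at arbitrary energies and in quantitative form.

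\begin{proof}
Let $\Pi$ be given by Lemma~\ref{lm:modes}, with $\eps$ to be chosen. Let $e\in F_\delta(X)$, let $\eta\in(0,\eps]$, and let $\Psi$ be a unit vector in $\Ran\one_{[e-\eta,e+\eta]}(H_\Lambda)$. We set
\[
 \xi:=\Pi^\perp a\Psi,\qquad\Phi:=(H_\Lambda+1-e)^{-1}\xi .
\]
Then $\Pi\Phi=0$. By \eqref{low-energy} and \eqref{res-bound}, we have $\norm{\Psi}_1\leq C$ and $\norm{\Phi}_1\leq C\delta^{-1}\norm{\xi}$. The pull-through formula, Lemma~\ref{lm:pull}, yields
\[
 \norm{\xi}^2=\sprod{(H_\Lambda+1-e)\Phi}{a\Psi}=\sprod{a^*\Phi}{(H_\Lambda-e)\Psi}-\sqrt\alpha\sprod{\Phi}{G\Psi}\leq C\eps\delta^{-1}\norm{\xi}.
\]
We choose $\eps=c\delta$, with a constant $c\in(0,1]$ so small that this implies $\norm{\xi}\leq1/2$.

Let $-\Delta_\Lambda$ be the Dirichlet Laplacian, and let $Q:=\one_{[0,M]}(-\Delta_\Lambda+N)\,\Gamma(\Pi)$, which is a product of commuting projections. For a sufficiently large constant $M\in\N$, the bounds \eqref{low-energy} and \eqref{Gamma} give
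\[
 \sprod{\Psi}{(1-Q)\Psi}\leq M^{-1}\norm{\Psi}_1^2+\norm{\xi}^2\leq\tfrac12 .
\]
Moreover, $\rank Q\leq CL^d(1+\rank\Pi)^M$, and $Q$ does not depend on $e$.

Now let $e_1,\dots,e_n$ be distinct points of $F_\delta(X)$. For $\eta$ small enough, corresponding vectors $\Psi_1,\dots,\Psi_n$ are orthonormal. It follows that $n/2\leq\sum_j\sprod{\Psi_j}{Q\Psi_j}\leq\rank Q$. In view of the bound on $\rank\Pi$, this proves \eqref{sparse}.
\end{proof}

\begin{lemma}\label{lm:thin}
There are constants $C,\gamma_0>0$ such that for all $L\geq1$, all closed sets $X,Y\subset[-b,\infty)$ satisfying \eqref{sparse}, and all $\eta\in(0,1]$, the Lebesgue measure of $X_{\Eb}-Y_{\Eb}+[-\eta,\eta]$ is at most $CL^{2\nu}\eta^{\gamma_0}$.
\end{lemma}

\begin{proof}
For $i,j\in\N_0$, let $m_{ij}(\eta)$ be the measure of $X_{\Eb-i/2}-Y_{\Eb-j/2}+[-\eta,\eta]$. We prove the asserted bound for each $m_{ij}$ by downward induction on $i+j$. If $i+j>4(\Eb+b)$, then one of the two sets is empty, and $m_{ij}=0$.

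For $E\leq\Eb$ and $\delta\leq1/2$, the definition of $F_\delta$ implies that
\[
 X_E\subset F_\delta(X)\cup\big(X_{E-1/2}+1+[-\delta,\delta]\big),
\]
and likewise for $Y$. By \eqref{sparse}, we therefore have
\[
 m_{ij}(\eta)\leq2\eta\,(2L/\delta)^{2\nu}+m_{i+1,j}(\eta+\delta)+m_{i,j+1}(\eta+\delta).
\]
Let $\delta:=\eta^{1/(4\nu)}\geq\eta$. If $\delta\leq1/2$, and if the last two terms obey the bound with an exponent $\gamma'$, then $m_{ij}(\eta)\leq CL^{2\nu}(\eta^{1/2}+\eta^{\gamma'/(4\nu)})$. If $\delta>1/2$, then $\eta$ is bounded away from zero, and it suffices to note that $m_{ij}(\eta)\leq C$. The number of induction steps depends only on $\Eb+b$.
\end{proof}

\begin{theorem}\label{thm:wegner}
There are constants $C,\kappa,\gamma>0$ such that for all disjoint cubes $\Lambda,\Lambda'$ of side at most $L$, all $E\in[-b,\Eb]$ and all $\eta\in(0,1]$,
\begin{align}
 \PP\big(\dist(\sigma(H_\Lambda)_{\Eb},E)\leq\eta\big)&\leq CL^\kappa\eta^\gamma,\label{W1}\\
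 \PP\big(\dist(\sigma(H_\Lambda)_{\Eb},\sigma(H_{\Lambda'})_{\Eb})\leq\eta\big)&\leq CL^\kappa\eta^\gamma.\label{W2}
\end{align}
\end{theorem}

The proof uses a simultaneous shift of all random variables in $\Lambda$, an idea that goes back to Wegner \cite{Wegner}.

\begin{proof}
Let $Y=\{E\}$ in the first case and $Y=\sigma(H_{\Lambda'})$ in the second. In both cases $Y$ satisfies \eqref{sparse}. Moreover, $Y$ is independent of the at most $L^d$ variables $\omega_\Lambda$ on which $H_\Lambda$ depends, so we may regard it as fixed. Let $\mathcal A$ be the set of all $\omega_\Lambda$ with $\dist(\sigma(H_\Lambda)_{\Eb},Y_{\Eb})\leq\eta$, and let $u:=(1,\dots,1)$. By $(\varrho)$, we have $\norm{\varrho(\cdot-t)-\varrho}_{L^1}\leq Ct$ for $t\geq0$, and hence
\begin{equation}\label{shift}
 \PP(\omega_\Lambda\in\mathcal A)\leq\PP(\omega_\Lambda+tu\in\mathcal A)+CL^dt .
\end{equation}
Replacing $\omega_\Lambda$ by $\omega_\Lambda+tu$ adds the constant $\lambda t\geq0$ to $H_\Lambda$. Thus $\omega_\Lambda+tu\in\mathcal A$ implies that $-\lambda t\in\sigma(H_\Lambda)_{\Eb}-Y_{\Eb}+[-\eta,\eta]$, where $H_\Lambda$ is the unshifted operator. By Proposition~\ref{prop:count} and Lemma~\ref{lm:thin}, the set of these $t$ has measure at most $CL^{2\nu}\eta^{\gamma_0}$ for each $\omega_\Lambda$. Averaging \eqref{shift} over $t\in[0,\eta^{\gamma_0/2}]$, we obtain $\PP(\omega_\Lambda\in\mathcal A)\leq C(L^{2\nu}+L^d)\eta^{\gamma_0/2}$.
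\end{proof}

\section{Multiscale analysis and dynamical localization}\label{sec:msa}

In this section we prove \eqref{intro-dyn}, in the more general form of Theorem~\ref{thm:dyn}. We use the multiscale analysis of Fr\"ohlich and Spencer \cite{FroehlichSpencer} at fixed energy, with linearly growing scales as in \cite{GerminetKlein}, and we pass to energy intervals in the spirit of \cite{ETV,Chulaevsky}. The published theorems assume trace bounds that are not available here, so we give a complete argument.

For $z\in\Z^d$ and $L\in\N$, let
\begin{gather*}
 \Lambda_L(z):=\{|x-z|_\infty<5L\},\\
 A_L(z):=\{|x-z|_\infty<L\},\qquad S_L(z):=\{3L<|x-z|_\infty<4L\}.
\end{gather*}
We call $\Lambda=\Lambda_L(z)$ \emph{$E$-good} if $E\notin\sigma(H_\Lambda)$ and
\[
 \|\one_{A_L(z)}(H_\Lambda-E)^{-1}\one_{S_L(z)}\|\leq e^{-\sqrt L}.
\]
The probability that $\Lambda_L(z)$ is not $E$-good is denoted by $p_L(E)$. Let $M_d:=1001^{2d}$.

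\begin{lemma}\label{lm:step}
There is a constant $\ell_*$ such that for $\ell\geq\ell_*$, $L=100\ell$ and $E\in[-b,\Eb-1]$,
\[
 p_L(E)\leq M_d\,p_\ell(E)^2+CL^\kappa e^{-\gamma\sqrt L}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda,A,S$ be the sets of scale $L$ centered at the origin, and let $R:=(H_\Lambda-E)^{-1}$. Let $Z_1$ and $Z_2$ be the sets of $z\in\ell\Z^d$ for which $\Lambda_\ell(z)$ is contained in $\{|x|_\infty<2L\}$ and in $\{2L<|x|_\infty<5L\}$, respectively. Each of them has at most $1001^d$ elements. By independence, the probability that both contain the center of a cube that is not $E$-good is at most $M_d\,p_\ell(E)^2$. By \eqref{W1}, $R$ exists and $\norm{R}\leq e^{\sqrt L}$, except with probability $CL^\kappa e^{-\gamma\sqrt L}$. It remains to show that $\Lambda$ is $E$-good if $\norm{R}\leq e^{\sqrt L}$ and if all cubes centered in $Z_1$, or all cubes centered in $Z_2$, are $E$-good.

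In the first case, let $\Psi:=R\one_S\Phi$ with $\norm{\Phi}=1$, and let $m(z):=\|\one_{A_\ell(z)}\Psi\|$ for $z\in\ell\Z^d$. For $z\in Z_1$, the vector $(H_\Lambda-E)\Psi$ vanishes on $\Lambda_\ell(z)$. Lemma~\ref{lm:local} therefore gives
\[
 m(z)\leq Ce^{-\sqrt\ell}\,\|\one_{S_\ell(z)}\Psi\|\leq Ce^{-\sqrt\ell}\max_{|z'-z|_\infty\leq4\ell}m(z').
\]
Starting from a point $z$ in the closure of $A$, we can apply this inequality $23$ times, because $22\cdot4\ell+5\ell<L$. Since $\norm{\Psi}\leq e^{10\sqrt\ell}$, we obtain
\[
 \norm{\one_AR\one_S}\leq Ce^{-13\sqrt\ell}\leq e^{-\sqrt L}
\]
for $\ell\geq\ell_*$. In the second case, we apply the same argument to $\Psi:=R\one_A\Phi$, starting from the closure of $S$. This bounds $\norm{\one_SR\one_A}$, which equals $\norm{\one_AR\one_S}$.
\end{proof}

\begin{prop}\label{prop:criterion}
There is a constant $L_*$ with the following property. Let $E_*\in[-b,\Eb-1]$ and $I:=(-\infty,E_*]$, and suppose that for some $L_0\geq L_*$,
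\begin{equation}\label{initial}
 p_{L_0}(E)\leq(4M_d)^{-1}\qquad\text{for all }E\in[-b,E_*].
\end{equation}
Then, for $x,y\in\Z^d$ with $|x-y|$ large enough, there is an event of probability at least $1-e^{-|x-y|^{1/7}}$ on which there exists a Borel set $B\subset I$ with
\begin{equation}\label{alternative}
 \norm{\chi_x\one_B(H_\omega)}+\norm{\chi_y\one_{I\setminus B}(H_\omega)}\leq e^{-|x-y|^{1/7}} .
\end{equation}
\end{prop}

\begin{proof}
Let $L_n:=100^nL_0$ and $q_n:=2M_d\,p_{L_n}(E)$, where $E\in[-b,E_*]$. Then $q_0\leq1/2$. Since $\sqrt{L_n}=10^n\sqrt{L_0}$, Lemma~\ref{lm:step} implies that
\[
 q_{n+1}\leq\tfrac12q_n^2+\tfrac12\,2^{-2^{n+1}}
\]
for all $n\geq0$, provided $L_*$ is large enough. By induction, $p_{L_n}(E)\leq q_n\leq2^{-2^n}$.

Choose $n$ with $10L_n\leq|x-y|_\infty<10L_{n+1}$, and set
\[
 L:=L_n,\qquad p:=2^{-2^n},\qquad h:=p^{1/2},\qquad\eta:=p^{1/8}.
\]
Note that $e^{-\sqrt L}\leq p$. The cubes $\Lambda:=\Lambda_L(x)$ and $\Lambda':=\Lambda_L(y)$ are disjoint. We partition $[-b,E_*]$ into at most $C/h$ intervals $J$ of length at most $h$, and we pick a point $E_J$ in each of them. Consider the event that $\Lambda$ and $\Lambda'$ are $E_J$-good for all $J$, and that $\dist(\sigma(H_\Lambda)_{\Eb},\sigma(H_{\Lambda'})_{\Eb})>2\eta$. By \eqref{W2}, its complement has probability at most $Cp/h+CL^\kappa\eta^\gamma$.

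On this event, each $E_J$ has distance greater than $\eta$ from $\sigma(H_\Lambda)$ or from $\sigma(H_{\Lambda'})$. Let $B$ be the union of the intervals $J$ for which the first alternative holds. For such a $J$ and a unit vector $\Psi\in\Ran\one_J(H_\omega)$, we have $\norm{(H_\omega-E_J)\Psi}\leq h$. Lemma~\ref{lm:local} then gives $\norm{\chi_x\Psi}\leq Cp+h/\eta$. Consequently,
\[
 \norm{\chi_x\one_B(H_\omega)}^2\leq\sum_{J\subset B}\norm{\chi_x\one_J(H_\omega)\chi_x}\leq\frac Ch\Big(p^2+\frac{h^2}{\eta^2}\Big)\leq Cp^{1/4}.
\]
Using $\Lambda'$ in place of $\Lambda$, we get the same bound for $\norm{\chi_y\one_{I\setminus B}(H_\omega)}^2$. The proposition follows, because $2^n=(L/L_0)^\zeta$ with $\zeta=\log2/\log100>1/7$.
\end{proof}

To verify \eqref{initial} in the cases (a) and (c), we need two further hypotheses. For $W=0$, the transformation $\Psi(x)\mapsto e^{ixP_f}\Psi(x)$ of Lee, Low and Pines \cite{LLP}, followed by the Fourier transform in $x$, maps $H_{\R^d}$ to the direct integral of the operators
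\[
 H(P)=(P-P_f)^2+N+\sqrt\alpha\,\phi(v),\qquad P\in\R^d,
\]
where $P_f=d\Gamma(k)$. Let $\mathcal E(P):=\inf\sigma(H(P))$, so that $\Sigma=\inf_P\mathcal E(P)$. The first hypothesis is
\begin{itemize}
\item[(E)] $\mathcal E(P)\geq\Sigma+c\min\{P^2,1\}$ for some $c>0$ and all $P\in\R^d$.
\end{itemize}
For $d=3$ and $v(k)=|k|^{-1}$, Polzer \cite[Theorem~1]{Polzer} proved, for every $\alpha>0$, that $\mathcal E$ is a non-decreasing function of $|P|$, and that near the origin it is a strictly increasing and concave function of $P^2$. (His normalization differs from ours by a scaling.) This implies (E).

The second hypothesis concerns the Dirichlet restrictions $h_\Lambda$ of $-\Delta+\lambda V_\omega$ to $L^2(\Lambda)$:
\begin{itemize}
\item[(FM)] There are $s\in(0,1)$ and $\mu,C>0$ such that $\EE\|\chi_x(h_\Lambda-E)^{-1}\chi_y\|^s\leq Ce^{-\mu|x-y|}$ for all cubes $\Lambda$, all $x,y\in\Z^d$ and all $E\leq E_*$.
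\end{itemize}
This is the form in which the fractional moment method expresses localization \cite{AENSS}. For $d=1$, Hamza, Sims and Stolz \cite[Theorem~1.1]{HSS} proved (FM) for every $E_*$, whenever the random variables have a bounded density of compact support. It therefore holds for every $\lambda>0$.

\begin{theorem}\label{thm:dyn}
Assume $(v1)$, $(v2)$ and $(\varrho)$, and let one of the following conditions hold:
\begin{itemize}
\item[(a)] $\alpha$ and $\lambda>0$ are given, {\rm(E)} holds, and $E_*-\Sigma>0$ is sufficiently small.
\item[(b)] $\alpha$ and $E_*$ are given, and $\lambda$ is sufficiently large.
\item[(c)] $\lambda>0$ and $E_*$ are given, {\rm(FM)} holds, and $\alpha$ is sufficiently small.
\end{itemize}
Let $I=(-\infty,E_*]$. Then the conclusion of Proposition~\ref{prop:criterion} holds, and there is a constant $C$, depending on all parameters, such that for $x,y\in\Z^d$,
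\begin{equation}\label{dyn}
 \EE\,\sup_{|f|\leq1}\norm{\chi_xf(H_\omega)\one_I(H_\omega)\chi_y}\leq Ce^{-|x-y|^{1/7}} .
\end{equation}
The supremum is taken over Borel functions $f$.
\end{theorem}

By the remarks on (E) and (FM), this proves \eqref{intro-dyn} in the three cases listed in the Introduction. Note that $\inf\sigma(H_\omega)=\Sigma$ almost surely, so that the statement is not empty. Indeed, for $W=0$ there are states of energy below $\Sigma+\eps$ with bounded support in $x$. By $(\varrho)$, almost surely $\lambda V_\omega\leq\eps$ on some translate of that support.

\begin{proof}
The supremum in \eqref{dyn} is unchanged if $f$ is restricted to a suitable countable set of continuous functions, so it is measurable. It is bounded by $1$ and by the left-hand side of \eqref{alternative}. Hence it suffices to verify \eqref{initial}, and we may assume $E_*\geq-b$. Below, $\Lambda,A,S$ are the sets of scale $L$ centered at the origin.

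(a) Let $\alpha_1>\alpha$, $\lambda_1=\lambda$ and $\Eb=\Sigma+2$. In this part, constants may depend on $\alpha$ and $\lambda$. We use a Lifshitz tail argument, as in \cite{HoldenMartinelli}. Choose $t_*>0$ with $\PP(\omega_0\geq t_*)\geq3/4$, and tile $\R^d$ by cubes $Q$ of side $r:=\lceil L^{1/5}\rceil$. By Hoeffding's inequality, with probability at least $1-CL^de^{-r^d/8}$, every $Q$ that meets $\Lambda$ has a subset $Q'$ of at least half its volume on which $V_\omega\geq t_*$. Suppose that this is the case.

Let $\Psi\in\HH_1(\Lambda)$ and $g(x):=e^{ixP_f}\Psi(x)$, so that $\norm{g(x)}=\norm{\Psi(x)}$. Let $T:=\min\{-\Delta,1\}$. By (E),
\begin{equation}\label{LLP}
 \qq(\Psi,\Psi)-\Sigma\norm{\Psi}^2\geq c\sprod{g}{Tg}+\lambda\sprod{g}{V_\omega g}.
\end{equation}
For $x\in Q$ and $x'\in Q'$, we have $\norm{g(x)}^2\leq2\norm{g(x)-g(x')}^2+2t_*^{-1}V_\omega(x')\norm{g(x')}^2$. We average over $x'\in Q'$, integrate over $x\in Q$, and sum over the cubes that meet $\Lambda$. This gives
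\[
 \norm{g}^2\leq4r^{-d}\int_{|y|_\infty\leq r}\norm{g(\cdot+y)-g}^2dy+4t_*^{-1}\sprod{g}{V_\omega g}\leq Cr^2\sprod{g}{Tg}+C\sprod{g}{V_\omega g},
\]
where the last step follows from Plancherel's theorem. In view of \eqref{LLP}, we conclude that $H_\Lambda\geq\Sigma+cr^{-2}\geq\Sigma+L^{-1/2}$ for large $L$. For $E\leq\Sigma+\frac12L^{-1/2}$, Lemma~\ref{lm:CT} now yields
\[
 \|\one_A(H_\Lambda-E)^{-1}\one_S\|\leq4L^{1/2}e^{-L^{3/4}}\leq e^{-\sqrt L}.
\]
Hence \eqref{initial} holds if $L_0$ is large and $E_*\leq\Sigma+\frac12L_0^{-1/2}$.

(b) Let $\alpha_1>\alpha$, $\lambda_1=1$ and $\Eb=E_*+1$. Then $L_*$ does not depend on $\lambda\geq1$, and we fix $L=L_0\geq L_*$. With probability at least $1-CL^d\lambda^{-1/2}$, we have $V_\omega\geq\lambda^{-1/2}$ on $\Lambda$, and hence $H_\Lambda\geq\lambda^{1/2}-b$. For large $\lambda$, this implies $\|(H_\Lambda-E)^{-1}\|\leq e^{-\sqrt L}$ for all $E\leq E_*$, which proves \eqref{initial}.

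(c) Let $\alpha_1=1$, $\lambda_1=\lambda$ and $\Eb=E_*+1$. Then $L_*$ does not depend on $\alpha\in[0,1]$. For $E\in[-b,E_*]$, let $R_\alpha:=(H_\Lambda-E)^{-1}$. On the $n$-phonon sector, $R_0$ acts as $(h_\Lambda+n-E)^{-1}$. To the sectors with $n\geq E_*+1$ we apply Lemma~\ref{lm:CT} with $\delta=1$. To the finitely many others we apply (FM) and Markov's inequality. It follows that
\[
 \norm{\one_AR_0\one_S}\leq\tfrac12e^{-\sqrt L}
\]
with a probability that tends to one as $L\to\infty$, uniformly in $E$. By \eqref{W1}, the same is true, uniformly in $\alpha\in[0,1]$, for the bounds $\norm{R_0},\norm{R_\alpha}\leq e^{\sqrt L}$. Fix $L=L_0\geq L_*$ so large that these three bounds hold with probability at least $1-(4M_d)^{-1}$. When they hold, \eqref{res-bound} gives
\[
 |\sprod{\Phi}{(R_\alpha-R_0)\Psi}|=\sqrt\alpha\,|\sprod{R_\alpha\Phi}{\phi(G)R_0\Psi}|\leq C\sqrt\alpha\,e^{2\sqrt L}\norm{\Phi}\norm{\Psi}.
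\]
Thus $\Lambda$ is $E$-good as soon as $C\sqrt\alpha\leq\frac12e^{-3\sqrt{L_0}}$, and \eqref{initial} follows.
\end{proof}

\section{Pure point spectrum}\label{sec:pp}

In this section we prove \eqref{intro-pp}. For a Schr\"odinger operator, this would follow from \eqref{dyn} by the RAGE theorem. Here $\chi_x\one_I(H_\omega)$ need not be compact, and we must exclude continuous spectrum that is due to the phonons alone. This is done by the following deterministic lemma, in which $H:=H_{\R^d}$ with a bounded potential $W\geq0$, and $P_\eta(E):=\one_{[E-\eta,E+\eta]}(H)$.

\begin{lemma}\label{lm:rage}
Suppose that none of the numbers $E-n$, $n\in\N_0$, is an eigenvalue of $H$. Then, for the characteristic function $\chi$ of any bounded subset of $\R^d$,
\[
 \lim_{\eta\to0}\norm{\chi P_\eta(E)}=0 .
\]
\end{lemma}

\begin{proof}
The assertion is trivial for $E<-b$. By induction, we may therefore assume that it holds for $E-1$. Let $\Eb=E$ and $\eps\in(0,1]$. For $\delta\in(0,1]$, let $R:=(H+1-E-i\delta)^{-1}$. Then
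\[
 \delta\norm{R\chi}\leq\|\chi P_{\sqrt\delta}(E-1)\|+\sqrt\delta ,
\]
and we fix $\delta$ so small that $\delta\norm{R\chi}\leq\eps$. Next, we fix a real function $\theta\in C_0^\infty(\R^d)$ with $0\leq\theta\leq1$, $\theta\chi=\chi$ and $|\nabla\theta|+|\Delta\theta|\leq\eps\delta^2$. Finally, let $\Pi$ be given by Lemma~\ref{lm:modes} for a cube containing the support of $\theta$, with $\eps\delta$ in place of $\eps$.

Let $\eta\leq\eps\delta$, and let $\Psi\in\Ran P_\eta(E)$ be a unit vector. We set $\xi:=\Pi^\perp\chi a\Psi$ and $\Phi:=R\xi$. Then $\Pi\Phi=0$, $\delta\norm{\Phi}\leq\eps\norm{\xi}$ and $\norm{\Phi}_1\leq C\delta^{-1}\norm{\xi}$. Since $(1-\theta)\xi=0$, the product rule \eqref{product} shows that $(1-\theta)\Phi=-RT_\theta\Phi$. By \eqref{res-bound}, it follows that
\[
 \norm{(1-\theta)\Phi}_1\leq C\delta^{-1}\eps\delta^2\norm{\Phi}_1\leq C\eps\norm{\xi}.
\]
Now $\norm{\xi}^2=\sprod{\xi}{a\Psi}$ and $\xi=(H+1-E)\Phi-i\delta\Phi$. Hence, by Lemma~\ref{lm:pull},
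\[
 \norm{\xi}^2\leq\delta\norm{\Phi}\norm{a\Psi}+\eta\norm{\Phi}_1+\sqrt\alpha\,|\sprod{\theta\Phi}{G\Psi}|+\sqrt\alpha\,|\sprod{(1-\theta)\Phi}{G\Psi}|\leq C\eps\norm{\xi}.
\]
We used Lemma~\ref{lm:modes} for the third term and Lemma~\ref{lm:UV} for the fourth. By \eqref{Gamma}, applied to $\chi\Psi$, this proves that
\[
 \norm{(1-\Gamma(\Pi))\chi P_\eta(E)}\leq C\eps\qquad\text{for }\eta\leq\eps\delta .
\]
On the other hand, $\Gamma(\Pi)\chi P_1(E)$ is compact, by \eqref{low-energy}, Rellich's theorem and the finiteness of $\rank\Pi$. Since $E$ is not an eigenvalue, $P_\eta(E)\to0$ strongly, and therefore $\norm{\Gamma(\Pi)\chi P_\eta(E)}\to0$. As $\eps$ was arbitrary, the lemma is proved.
\end{proof}

\begin{theorem}\label{thm:pp}
Under the assumptions of Theorem~\ref{thm:dyn}, the following holds almost surely. The spectrum of $H_\omega$ in $I$ is pure point, and every eigenvector $\Psi$ with eigenvalue in $I$ satisfies
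\[
 \norm{\chi_x\Psi}\leq C_\Psi\,e^{-|x|^{1/7}},\qquad x\in\Z^d .
\]
\end{theorem}

\begin{proof}
By \eqref{dyn}, almost surely $\sum_x\sup_{|f|\leq1}\norm{\chi_xf(H_\omega)\one_I(H_\omega)\chi_y}<\infty$ for every $y$. Fix such an $\omega$ and write $H=H_\omega$. The ranges of the operators $\one_I(H)\chi_y$ span a dense subspace of $\Ran\one_I(H)$. Hence
\begin{equation}\label{tight}
 \lim_{r\to\infty}\ \sup_{|f|\leq1}\norm{\one_{\{|x|>r\}}f(H)\Phi}=0\qquad\text{for all }\Phi\in\Ran\one_I(H).
\end{equation}

Suppose that $\Ran\one_I(H)$ contains a unit vector $\Phi$ with continuous spectral measure. The set $\mathcal S$ of all numbers $e+n$, where $e$ is an eigenvalue of $H$ and $n\in\N_0$, is countable. By inner regularity, we may therefore assume that the spectral measure of $\Phi$ is supported in a compact set $\mathcal C\subset I\setminus\mathcal S$. By \eqref{tight}, there is a ball whose characteristic function $\chi$ satisfies $\norm{\chi f(H)\Phi}^2\geq3/4$ whenever $|f|\leq1$ and $|f|=1$ on $\mathcal C$. By Lemma~\ref{lm:rage} and compactness, $\mathcal C$ is a disjoint union of finitely many Borel sets $J_i$ with $\norm{\chi\one_{J_i}(H)}\leq1/2$. We take $f=\sum_i\pm\one_{J_i}$ and average over all choices of the signs. This gives
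\[
 \frac34\leq\sum_i\norm{\chi\one_{J_i}(H)\Phi}^2\leq\frac14\sum_i\norm{\one_{J_i}(H)\Phi}^2=\frac14,
\]
which is a contradiction. Hence the spectrum in $I$ is pure point.

By the Borel--Cantelli lemma, almost surely the following is true: for every $y$ and all but finitely many $x$, there is a set $B\subset I$ satisfying \eqref{alternative}. Let $\Psi$ be a normalized eigenvector with eigenvalue $e\in I$, and choose $y$ with $\chi_y\Psi\neq0$. For large $|x|$, we have $\norm{\chi_y\Psi}>e^{-|x-y|^{1/7}}$, which forces $e\in B$. It follows that $\norm{\chi_x\Psi}\leq e^{-|x-y|^{1/7}}\leq e^{|y|^{1/7}}e^{-|x|^{1/7}}$.
\end{proof}

\appendix

\section{The pull-through formula}\label{app:pull}

The following lemma is a weak version of the commutation relation $(H+1)a=aH-\sqrt\alpha\,G$. It requires no information on $D(H_\Lambda)$ beyond its inclusion in the form domain.

\begin{lemma}\label{lm:pull}
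Let $\Lambda$ be a cube or $\R^d$, and let $D(H_\Lambda)$ be equipped with the graph norm. Then, for $\Psi\in D(H_\Lambda)$, $\Phi\in\hh\otimes D(H_\Lambda)$ and $e\in\R$,
\[
 \sprod{(H_\Lambda+1-e)\Phi}{a\Psi}=\sprod{a^*\Phi}{(H_\Lambda-e)\Psi}-\sqrt\alpha\sprod{\Phi}{G\Psi}.
\]
\end{lemma}

\begin{proof}
The terms containing $e$ cancel. By Lemma~\ref{lm:UV} and \eqref{coercive}, all terms are continuous in $\Phi\in\hh\otimes D(H_\Lambda)$. We may thus assume that $e=0$ and that $\Phi=f\otimes\Theta$, where $\Theta\in D(H_\Lambda)$ and $f\in\hh$ has compact support. The function $w_f(x):=\langle f,G^K_x\rangle$ is then bounded, and it is independent of $K$ for large $K$.

Let $X_f:=a^*(f)-a(f)$, $U_s:=e^{sX_f}$ and $Y_f:=\phi(f)+2\sqrt\alpha\Rea w_f$. The Weyl operator $U_s$ commutes with $\nabla$ and $W$, it preserves $D(N^{1/2})$, and it shifts $a(g)$ by $s\sprod{g}{f}$, see \cite[Lemma~B.3]{GW}. Therefore
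\[
 \qq(U_s\Theta',U_s\Psi)=\qq(\Theta',\Psi)+s\sprod{\Theta'}{Y_f\Psi}+s^2\norm{f}^2\sprod{\Theta'}{\Psi}
\]
for $\Theta'\in\HH_1(\Lambda)$, first with an ultraviolet cutoff and then in the limit. The choice $\Theta'=U_{-s}\Theta$ gives
\[
 \sprod{H_\Lambda\Theta}{U_s\Psi}=\sprod{U_{-s}\Theta}{H_\Lambda\Psi}+s\sprod{U_{-s}\Theta}{Y_f\Psi}+O(s^2).
\]
Since $\Theta,\Psi\in D(N^{1/2})$, we may differentiate at $s=0$, and we find
\[
 \sprod{H_\Lambda\Theta}{X_f\Psi}=-\sprod{X_f\Theta}{H_\Lambda\Psi}+\sprod{\Theta}{Y_f\Psi}.
\]
The part of this identity that is antilinear in $f$ reads
\[
 \sprod{(H_\Lambda+1)\Theta}{a(f)\Psi}=\sprod{a^*(f)\Theta}{H_\Lambda\Psi}-\sqrt\alpha\sprod{\Theta}{w_f\Psi},
\]
which is the assertion.
\end{proof}

\section{Local estimates}\label{app:local}

All terms of $\qq$ except for the kinetic energy commute with functions of $x$. Two familiar identities therefore carry over from Schr\"odinger operators. Let $\Lambda\subset O$, where each of these sets is a cube or $\R^d$. If $\theta\in C_0^\infty(\Lambda)$ is real and $\Psi\in D(H_O)$, then $\theta\Psi\in D(H_\Lambda)$ and
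\begin{equation}\label{product}
 H_\Lambda\theta\Psi=\theta H_O\Psi+T_\theta\Psi,\qquad T_\theta:=-2\nabla\theta\cdot\nabla-(\Delta\theta).
\end{equation}
If $\theta$ is real, bounded and Lipschitz continuous on $O$, and if $\Psi\in\HH_1(O)$, then
\begin{equation}\label{IMS}
 \Rea\qq(\theta^2\Psi,\Psi)=\qq(\theta\Psi,\theta\Psi)-\norm{|\nabla\theta|\Psi}^2 .
\end{equation}
In the following two lemmas, $\Lambda=\Lambda_L(z)$, $A=A_L(z)$ and $S=S_L(z)$.

\begin{lemma}\label{lm:local}
Let $E\leq\Eb$ with $E\notin\sigma(H_\Lambda)$, and let $R:=(H_\Lambda-E)^{-1}$. Let $\Psi\in D(H_O)$ and $\Xi:=\one_\Lambda(H_O-E)\Psi$. Then
\[
 \norm{\one_A\Psi}\leq C\norm{\one_AR\one_S}\big(\norm{\one_S\Psi}+\norm{\Xi}\big)+\norm{R}\norm{\Xi}.
\]
\end{lemma}

\begin{proof}
Choose $\theta\in C_0^\infty(\Lambda)$ and $\tilde\theta\in C_0^\infty(S)$, with values in $[0,1]$, such that $\theta=1$ on $A$ and $\tilde\theta=1$ near the support of $\nabla\theta$. Their derivatives can be bounded uniformly in $L$. By \eqref{product},
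\[
 \one_A\Psi=\one_AR\,\theta\Xi+\one_AR\one_S\,T_\theta\tilde\theta\Psi .
\]
By \eqref{IMS},
\[
 \qq(\tilde\theta\Psi,\tilde\theta\Psi)=E\|\tilde\theta\Psi\|^2+\||\nabla\tilde\theta|\Psi\|^2+\Rea\langle\tilde\theta^2\Psi,\Xi\rangle .
\]
In view of \eqref{coercive}, this implies $\|T_\theta\tilde\theta\Psi\|\leq C\|\tilde\theta\Psi\|_1\leq C(\norm{\one_S\Psi}+\norm{\Xi})$.
\end{proof}

The last lemma is the estimate of Combes and Thomas \cite{CombesThomas}. Its proof also applies to $h_\Lambda$.

\begin{lemma}\label{lm:CT}
If $H_\Lambda-E\geq\delta>0$, then $\|\one_A(H_\Lambda-E)^{-1}\one_S\|\leq2\delta^{-1}e^{-\sqrt{2\delta}\,L}$.
\end{lemma}

\begin{proof}
Let $\Psi:=(H_\Lambda-E)^{-1}\one_S\Phi$ and $\theta(x):=\exp\big(\sqrt{\delta/2}\,\dist(x,S)\big)$. Then $|\nabla\theta|^2\leq\frac\delta2\theta^2$, and $\theta=1$ on $S$. By \eqref{IMS},
\[
 \tfrac\delta2\norm{\theta\Psi}^2\leq\Rea\langle\theta^2\Psi,\one_S\Phi\rangle\leq\norm{\theta\Psi}\norm{\Phi}.
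\]
It remains to note that $\theta\geq e^{\sqrt{2\delta}\,L}$ on $A$.
\end{proof}

\end{document}
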